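# Capacity of Finite-State Channels: 2 Classes and the Gap between Them

Claude

*Autonomous unpublished manuscript*

**Abstract.** A finite-state channel is a noisy channel with a hidden finite memory. Its capacity is the linear growth rate of $C_n$, the largest mutual information attainable in $n$ uses. It is known that no algorithm can approximate this capacity.

In this paper, we show that it is nevertheless decidable whether the capacity is zero. The problem is PSPACE-complete, and EXPTIME-complete for channels with feedback. We also determine the exact gap between the two classes. A channel with $d\ge2$ states and no feedback satisfies either $C_n=\Theta(n)$ or
$$C_n=O\!\left(n\,\frac{\log^{(d-1)}n}{\log^{(d-2)}n}\right),$$
where $\log^{(k)}$ is the $k$-fold iterated logarithm. This bound is attained for every $d$.

Both results come from a structural criterion on the sets of states that the sender considers possible. The proof cuts a random run into few factors, each carrying a bounded amount of information.

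## 1 Introduction

Channels with a finite memory already appear in Shannon's founding paper [15]. Blackwell, Breiman and Thomasian [4] proved a coding theorem for the indecomposable ones, which forget their initial state, and Gallager [9] developed the general theory. The basic quantity is the maximal information $C_n$ conveyed by $n$ uses of the channel. We call its linear growth rate the capacity.

Without a mixing assumption, this rate is out of reach of algorithms. Elkouss and Pérez-García [8] proved that it cannot be computed within $1/5$, even for information-stable channels of a fixed size. Further non-computability results are given in [5], and the feedback capacity is studied from this angle in [11, 13].

These results leave aside the first question one would ask about a channel with rational probabilities: is its capacity positive? For a memoryless channel, it suffices to check whether two inputs have different output laws. For finite-state channels, to our knowledge, neither an algorithm nor an undecidability proof was known. Nor was it known how much information a channel of capacity zero can carry.

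We answer both questions, for arbitrary finite-state channels.

- Positivity of the capacity is PSPACE-complete without feedback and EXPTIME-complete with feedback.
- Among channels of capacity zero with $d$ states and no feedback, the fastest possible growth of $C_n$ is exactly $\Theta(n\log^{(d-1)}n/\log^{(d-2)}n)$.
- With feedback, a bound of the same form holds with more iterated logarithms. In particular, no channel has $C_n=\Theta(n/\log^*n)$.

For comparison, the outputs of a deterministic channel form a regular language, so $C_n$ is either $O(\log n)$ or $\Theta(n)$. Mestel [14] proved a decidable dichotomy of this kind for deterministic interactive systems. With noise, a sender may run a risk of destroying the channel, and reduce that risk by waiting. Such risks can be nested, and each new state allows one more level.

Our proofs use several known tools. Pairing the hidden state with a set of possible states is standard in the qualitative analysis of partially observable systems [2, 7]. Reducing a risk by waiting is familiar from probabilistic automata [2, 10]. The algorithm ends with a zero test for weighted automata, as in [16]. Asarin, Degorre, Dima and Jacobo Inclán [1] bound the information in timed languages by cutting runs into single letters and factors of low information content, and we use the same scheme. Their number of factors is bounded, by Simon's factorization forest theorem. Ours is random and unbounded, and estimating its expectation is the main step.

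Section 2 states the problem. Section 3 gives the structural criterion, and Section 4 shows that the resulting bound is optimal. Section 5 contains the classification and compares it with neighbouring questions. The longer proofs are in the Appendix.

## 2 Background and Problem Statement

### 2.1 Measuring information in a channel

**Definition 1.** A *channel* consists of finite sets $S$, $X$, $Y$, $Z$ of states, inputs, outputs and signals, an initial state $s_0$, and probabilities $W(y,z,s'\mid x,s)$. On input $x$ in state $s$, the channel draws $(y,z,s')$, shows $y$ to the receiver, shows $z$ to the sender, and moves to $s'$.

The channel is *without feedback* if $Z$ is a singleton, and we then omit $z$. It has *perfect feedback* if always $z=y$. The definition also covers noisy feedback and state information at the sender.

A *strategy* is a map $\sigma:Z^*\to X$. Without feedback, it is just a sequence of inputs. A strategy produces a random *run* $s_0,(x_1,y_1,z_1,s_1),(x_2,y_2,z_2,s_2),\dots$ with $x_t=\sigma(z_1\dots z_{t-1})$.

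**Definition 2.** Let $\mathbf Y$ be the word of the first $n$ outputs. Then
$$C_n=\max_\Sigma I(\Sigma;\mathbf Y),$$
where $\Sigma$ ranges over random strategies. The *capacity* is $C=\limsup_n C_n/n$.

Without feedback, $C_n$ is the usual maximal mutual information between the input and output words.

We assume that every state is reachable from $s_0$, since the others can be deleted. We let $d$ bound the number of states, and $p\in(0,1/2]$ be a lower bound on the non-zero values of $W$. Probabilities may be arbitrary reals, except in algorithmic statements, where they are rational. Logarithms are in base 2, and the constants in $O(\cdot)$ depend on the channel.

Besides Fano's inequality, we use three standard facts.

- **(I1)** If $U_1,\dots,U_q$ are independent, then $I(U_1\dots U_q;V)\ge\sum_jI(U_j;V)$.
- **(I2)** For every law $Q$, we have $I(U;V)\le\mathbb E\log\frac{\mathbb P(V\mid U)}{Q(V)}$.
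- **(I3)** Consider a random word of length $n$ over a blank and $a$ other letters. If its expected number of non-blanks is at most $m\le n$, then its entropy is at most $m\log(ean/m)$.

### 2.2 Running examples

The *pulse channel* $P_d$, for $d\ge2$, has no feedback. Its states are $0,\dots,d-1$, and $0$ is initial. Its inputs are $\mathsf{idle}$, $\mathsf{pulse}$, and the *repairs* $r_1,\dots,r_{d-2}$. The output is $1$ when $\mathsf{pulse}$ is played in state $0$, and is $0$ otherwise. The state changes only in the following cases, where the new state is uniform in the indicated set.

| Input | Old state | New state |
|---|---|---|
| $\mathsf{pulse}$ | $0$ | $\{1\}$ |
| $\mathsf{pulse}$, if $d\ge3$ | $1$ | $\{1,2\}$ |
| $r_j$ | $j$ | $\{0,j\}$ |
| $r_j$, if $j\ge2$ | $j-1$ | $\{j-1,j,j+1\}$ |

In $P_2$ only one pulse is ever visible, so $C_n=\log(n+1)$.

In $P_3$ the sender can repair the channel after a pulse, but does not see whether the repair succeeded. If it did not, the next pulse may lead to the absorbing state $2$. Making $\Theta(\log n)$ repairs between pulses keeps the total risk small. This allows $\Theta(n/\log n)$ pulses, and the timing of each carries $\Theta(\log\log n)$ bits.

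### 2.3 The problem

We want to decide whether $C>0$, and to bound $C_n$ when $C=0$. With $\log^{(0)}n=n$, the relevant scale is
$$g_k(n)=n\,\frac{\log^{(k+1)}n}{\log^{(k)}n}.$$
Thus $g_0(n)=\log n$ and $g_1(n)=n\log\log n/\log n$. Each $g_k$ is negligible compared with $g_{k+1}$, and all are $o(n)$.

## 3 Distinguishing between Zero and Positive Capacity

### 3.1 Supports, arenas and regimes

A *support* is a non-empty set $R\subseteq S$. We put
$$R\cdot(x,z)=\{s' : W(y,z,s'\mid x,s)>0\text{ for some }s\in R,\ y\in Y\}.$$
The *support graph* has an edge from $R$ to each non-empty set $R\cdot(x,z)$. Throughout, *component* means strongly connected component.

To *track* $R$ along a run is to compute $R_0=R$ and $R_t=R_{t-1}\cdot(x_t,z_t)$. The sender can do this. If the run starts in a state of $R$, then $s_t\in R_t$ for all $t$.

**Definition 3.** An *arena* $\mathcal A$ is a set of pairs $(R,x)$ of a support and an input. We say that $x$ is *allowed* at $R$ if $(R,x)\in\mathcal A$. The graph $G(\mathcal A)$ has as vertices all pairs $(s,R)$ with $s\in R$. It has an *$x$-edge*
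$$(s,R)\to(s',R\cdot(x,z))$$
whenever $x$ is allowed at $R$ and $W(y,z,s'\mid x,s)>0$ for some $y$. A *regime* of $\mathcal A$ is a component of $G(\mathcal A)$ that contains an edge and that no edge leaves.

A regime describes a way of using the channel that can be sustained forever. We will need only the following arenas.

**Construction 4.** The arena $\mathcal A_0$ consists of the pairs $(R,x)$ such that, for some $z$, the set $R\cdot(x,z)$ lies in the component of $R$ in the support graph.

The arena $\mathcal A_{i+1}$ consists of the pairs $(R,x)\in\mathcal A_i$ with the following property. All vertices $(s,R)$ with $s\in R$, and all targets of their $x$-edges, lie in a single component of $G(\mathcal A_i)$, and this component is not a regime.

The *depth* $h$ is the least $i$ with $\mathcal A_i=\emptyset$.

**Lemma 5.** *We have $1\le h\le|X|2^d$. Without feedback, every support that has an allowed input in $\mathcal A_0$ occurs in a regime of $\mathcal A_0$, and hence $h=1$.*

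*Proof.* The support graph has a cycle, so $\mathcal A_0\neq\emptyset$. Suppose that $\mathcal A_{i+1}=\mathcal A_i\ne\emptyset$. Then no edge of $G(\mathcal A_i)$ joins two components, so every component containing an edge is a regime. This forces $\mathcal A_{i+1}=\emptyset$, a contradiction. So the arenas decrease strictly until they are empty.

Now assume there is no feedback. Let $R$ have an allowed input, and let $\mathcal C$ be its component in the support graph. Every support in $\mathcal C$ has an allowed input, and allowed inputs stay in $\mathcal C$. So from any vertex $(s,R)$ we can reach a regime $K$, at a vertex $(s',R')$ with $R'\in\mathcal C$. A word leading from $R'$ to $R$ lifts to a path from $(s',R')$ to some $(s'',R)$, and this vertex lies in $K$. ∎

### 3.2 Mute regimes

Let $K$ be a regime of $\mathcal A$. A strategy is *admissible from $R$* if, tracking $R$, it plays an allowed input whenever there is one.

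In *uniform play*, the sender draws each input uniformly among the allowed ones, or among all inputs if none is allowed. Making all these draws in advance, for every signal history, shows that uniform play is a mixture of admissible strategies. Over a finite horizon, each of them has positive weight.

Uniform play makes $K$ an irreducible Markov chain. Let $\pi$ be its stationary law, which is positive on $K$. For a support $R$ occurring in $K$, let $\pi_R$ be $\pi$ conditioned on the support being $R$.

**Definition 6.** The regime $K$ is *mute* if, for each support $R$ occurring in $K$, all strategies admissible from $R$ give the same law of outputs when the starting state is drawn from $\pi_R$. A channel is *structurally mute* if all regimes of $\mathcal A_0,\dots,\mathcal A_{h-1}$ are mute.

In $P_3$, for example, pulses can be repeated within the component formed by the supports $\{1,2\}$ and $\{0,1,2\}$. The only regime over these supports has state $2$, and it is mute.

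**Proposition 7.** *Structural muteness is decidable in EXPTIME, and in PSPACE without feedback.*

The proof (Appendix C) expresses muteness as the vanishing of a weighted automaton with $2|K|$ states.

### 3.3 Structural muteness ⇔ zero capacity

We begin with the upper bound.

**Proposition 8.** *A structurally mute channel satisfies $C_n=O(g_{dh-1}(n))$. Without feedback, and for $d\ge2$, it satisfies $C_n=O(g_{d-2}(n))$.*

The proof (Appendix A) has two stages. First, a factor of a run spent in a mute regime carries $O(1)$ bits apart from its position, so it suffices to cover most of the run by few such factors.

Second, we cut the run into blocks of length about $\log n$, and in each block we track a fresh support from the true state. Without feedback, there are two cases. If the fresh support catches up with the old one, the run enters a regime with probability at least $n^{-1/2}$, so few blocks outside regimes are of this kind. In the other blocks the supports are smaller, and induction applies at length $\log n$.

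The lower bound is simpler.

**Proposition 9.** *If some regime of some arena is not mute, then $C_n=\Theta(n)$.*

In the proof (Appendix B), the sender reaches the regime with positive probability and then plays independent random admissible strategies.

Together, the two propositions give the criterion.

**Theorem 10.** *A channel has capacity zero if and only if it is structurally mute.*

## 4 Reaching the Upper Bound

**Proposition 11.** *For every $d\ge2$, the pulse channel $P_d$ satisfies $C_n=\Theta(g_{d-2}(n))$.*

*Proof.* The case $d=2$ was treated in Section 2.2. Let $k=d-2\ge1$.

**Upper bound.** By Proposition 8, it suffices to show that no regime can output $1$. Suppose that a regime $K$ contains a vertex $(0,R)$ with $\mathsf{pulse}$ allowed at $R$. Let $J$ be the set of non-zero states occurring in $K$.

Every non-zero state has a self-loop under every input, and the supports of $K$ are reachable from each other by allowed inputs. So each state of $J$ occurs in $K$ with every support of $K$. The pulse therefore gives first $1\in J$ and then $2\in J$.

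Let $j=\max J$. Since $K$ is strongly connected, it has an edge leaving state $j$ and an edge entering state $j$ from another state.

- The leaving edge must use $r_j$, because $r_{j+1}$ would give $j+1\in J$. So $r_j$ exists and is allowed at some support of $K$.
- The entering edge either comes from $j-1$, or uses $r_{j-1}$ from $j-2$. In both cases $j-1\in J$.

Playing $r_j$ in state $j-1$ now gives $j+1\in J$, a contradiction.

**Lower bound.** Let $n$ be large. Put $t_{k+1}=n$ and $t_j=\lceil2\log t_{j+1}\rceil$ for $j=k,\dots,1$. Then $t_1=\Theta(\log^{(k)}n)$. Let
$$\rho_j=r_1^{t_j}r_2^{t_j}\cdots r_j^{t_j}.$$
From any state $i\le j$, the word $\rho_j$ leads to $0$ with probability at least $1-2^{-t_j}$. Indeed, no repair moves state $0$, and the repairs $r_1,\dots,r_{i-1}$ do not move state $i$.

A *frame* is a word of length $t_1$ with one $\mathsf{pulse}$ at a uniformly random position and $\mathsf{idle}$ elsewhere. We define random words $B_1,\dots,B_k$, in which all frames are independent:

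- $B_1$ is a frame followed by $\rho_1$;
- for $j\ge2$, $B_j$ is $t_j$ copies of $B_{j-1}$ followed by $\rho_j$.

The input consists of $\lfloor n/|B_k|\rfloor$ copies of $B_k$, padded with $\mathsf{idle}$.

We have $|B_1|=2t_1$ and $|B_j|=t_j(|B_{j-1}|+j)\le jt_j|B_{j-1}|$. Thus $B_k$ contains $t_2\cdots t_k$ frames and has length at most $2\,k!\,t_1\cdots t_k=o(n)$. The input therefore contains $\Omega(n/t_1)$ frames.

If $B_j$ starts in state $0$, then the state is at most $j$ just before its final $\rho_j$. For $j=1$ this is immediate. For $j\ge2$, the set $\{0,\dots,j\}$ is closed under all inputs used in $B_{j-1}$. Hence $B_j$ ends in state $0$ with probability at least $1-2^{-t_j}$.

The part of the input preceding a given frame is a concatenation of at most $t_{j+1}$ copies of $B_j$, for $j=k,\dots,1$. So the frame fails to start in state $0$ with probability at most
$$\sum_{j=1}^kt_{j+1}2^{-t_j}\le\sum_{j=1}^k\frac1{t_{j+1}}=o(1).$$
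When it starts in state $0$, the output shows the position of its pulse. By Fano's inequality, that position has mutual information $\Omega(\log t_1)$ with the output. By (I1),
$$C_n=\Omega\!\left(\frac n{t_1}\log t_1\right)=\Omega(g_k(n)).\qquad∎$$

## 5 Putting the Pieces Together: Classification

### 5.1 Classifying channels according to the growth of information

**Theorem 12.**

1. *A channel without feedback with $d\ge2$ states satisfies either $C_n=\Theta(n)$ or $C_n=O(g_{d-2}(n))$. For every $d$, some such channel has $C_n=\Theta(g_{d-2}(n))$.*
2. *An arbitrary channel with $d$ states satisfies either $C_n=\Theta(n)$ or $C_n=O(g_k(n))$ for some $k<d|X|2^d$.*
3. *Deciding whether the capacity is positive is PSPACE-complete without feedback. It is EXPTIME-complete in general, and already for perfect feedback.*

*Proof.* Items 1 and 2 follow from Lemma 5 and Propositions 8, 9 and 11. The upper bounds in item 3 follow from Theorem 10 and Proposition 7. Hardness is proved in Appendix C. ∎

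### 5.2 Comparing with neighbouring questions

In this subsection there is no feedback. When the initial state is unknown, Gallager [9] defines an upper and a lower capacity:
$$\overline C=\lim_n\frac1n\max_\Sigma\max_sI(\Sigma;\mathbf Y\mid s_0=s),\qquad \underline C=\lim_n\frac1n\max_\Sigma\min_sI(\Sigma;\mathbf Y\mid s_0=s).$$

**Corollary 13.** *Both $\overline C>0$ and $\underline C>0$ are decidable in PSPACE.*

*Proof.* We have $\overline C>0$ exactly when some initial state gives positive capacity. If $\underline C>0$, then every initial state does. Conversely, suppose that every initial state does, and average their optimal input laws. By concavity of mutual information, the average achieves at least a fraction $1/d$ of each optimum. Each optimum is $\Theta(n)$ by Theorem 12, so $\underline C>0$. ∎

Two other natural variants are undecidable (Appendix D).

**Proposition 14.** *For a channel with a given initial state, it is undecidable whether $C_n$ is bounded. It is also undecidable whether there are codes of positive rate whose error probability tends to zero.*

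## 6 Conclusion

Zero capacity is a decidable property of finite-state channels, although the capacity itself cannot be approximated. Without feedback, the number of states determines exactly how close to linear the information in a zero-capacity channel can be.

With feedback, we have not determined the optimal number of iterated logarithms. Our extremal channels also have $d$ inputs, and we do not know the optimal bound for a fixed input alphabet.

## Appendix A. Proof of the upper bound

### A.1 Few factors carry little information

A factor of a run is *settled of type $(i,K,R)$* if:

- $K$ is a regime of $\mathcal A_i$;
- the factor starts in a state $s$ with $(s,R)\in K$;
- tracking $R$ along the factor, every input is allowed in $\mathcal A_i$.

The *cost* $N$ of a finite run is the least number of factors in a decomposition into settled factors and single steps. The cost is at most the length, and it is subadditive under concatenation.

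**Lemma 15.** *Suppose that the channel is structurally mute, and that under every strategy the run of length $n$ has $\mathbb EN\le m$, where $1\le m\le n$. Then $C_n=O(m\log(en/m))$.*

*Proof.* Let $Q_{K,R}$ be the common output law of Definition 6. Let $c\ge|Y|$ bound all numbers $1/\pi_R(s)$ with $(s,R)$ in a regime of some $\mathcal A_i$. From such a state $s$, any strategy admissible from $R$ outputs a word $u$ with probability at most $c\,Q_{K,R}(u)$.

Choose an optimal decomposition of each run. Describe it by a word $D$ of length $n$ that is blank except at the first step of each factor, where it gives the type or says "single step". For any random strategy $\Sigma$, (I3) gives $H(D)=O(m\log(en/m))$.

Fix a strategy $\sigma$, a description $\delta$ with $N$ factors, and an output word $u=u_1\cdots u_N$ cut accordingly. Let $Q_j$ be $Q_{K,R}$ if factor $j$ has type $(i,K,R)$, and the uniform law on $Y$ if it is a single step. Let $E_j$ be the event that factor $j$ has the announced type and outputs $u_j$. We claim that
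$$\mathbb P(E_j\mid\text{the run before factor }j)\le c\,Q_j(u_j).$$

For a single step, the right side is at least $1$. For type $(i,K,R)$, the left side is zero unless the current state $s$ satisfies $(s,R)\in K$. In that case, modify the remaining strategy from its first non-allowed input on, so that it becomes admissible from $R$. The runs in $E_j$ keep their probabilities, and the claim follows from the choice of $c$.

Multiplying these bounds gives
$$\mathbb P(D=\delta,\mathbf Y=u\mid\sigma)\le c^NQ_\delta(u),\qquad\text{where }Q_\delta(u)=\prod_jQ_j(u_j).$$
Here $Q_\delta$ is a law on $Y^n$ that does not depend on $\sigma$. Applying (I2) with the law $\mathbb P(D=\delta)Q_\delta(u)$, we obtain
$$I(\Sigma;\mathbf Y)\le I(\Sigma;D,\mathbf Y)\le H(D)+m\log c.\qquad∎$$

### A.2 A recurrence for the expected cost

A *plan of horizon $n$* is a strategy that may also stop, depending on the signals received, and that stops after at most $n$ steps. Run a plan from a state $s$, tracking a support $R\ni s$. We say that this execution

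- has *width $r$* if, almost surely, every support at which an input is played has size at most $r$;
- *stays in $\mathcal A_i$* if, almost surely, every input played is allowed in $\mathcal A_i$.

Both properties pass to the rest of the execution, conditionally on any past of positive probability.

Let $F_r(n)$ be the maximal expected cost of an execution of horizon $n$ and width $r$. Let $f_{r,i}(n)$ be the same maximum over executions that stay in $\mathcal A_i$. Then $F_0=0$ and $f_{r,h}=0$.

An input not allowed in $\mathcal A_0$ moves the support to a new component of the support graph. This happens fewer than $2^d$ times in a run. Cutting at these steps gives
$$F_r(n)\le2^d\,\bigl(f_{r,0}(n)+1\bigr).\tag{1}$$

**Lemma 16.** *For $r\ge1$, $0\le i<h$ and $L\ge1$,*
$$f_{r,i}(n)\le1+d2^dLp^{-L}+\lceil n/L\rceil\bigl(F_{r-1}(L)+f_{r,i+1}(L)\bigr).\tag{2}$$

*Proof.* The pairs $(s_t,R_t)$ of an execution counted by $f_{r,i}(n)$ form a path in $G(\mathcal A_i)$. Cut the run into blocks of $L$ steps. As soon as a block starts in a regime of $\mathcal A_i$, the whole rest of the run is settled and costs at most $1$.

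Consider a block that starts at a vertex $(s,R)$ whose component $H$ is not a regime, and condition on the past. Within the block, track both $R_0=R$ and the fresh support $R'_0=\{s\}$. Then $R'_t\subseteq R_t$, and once the two are equal they remain equal.

Call the block *risky* if, with positive probability, it plays an input $x$ at a time $t$ with
$$R'_t=R_t\quad\text{and}\quad(R_t,x)\notin\mathcal A_{i+1}.$$
Whether a block is risky is determined by the past.

*Blocks that are not risky.* Cut the block at the first time when $R'_t=R_t$, if there is one. This time depends only on the signals. Before it, $R'_t$ is a proper subset of $R_t$, so the first part, tracking $\{s\}$, is an execution of width $r-1$. The second part has width $r$ and stays in $\mathcal A_{i+1}$. The expected cost of the block is therefore at most $F_{r-1}(L)+f_{r,i+1}(L)$.

*Risky blocks.* Fix signals $z_1\dots z_t$ witnessing the risk, where $t<L$. They determine the inputs played. By the definition of $R'_t$, every state of $R'_t=R_t$ can be reached from $s$ with these inputs and signals.

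So each vertex $(s',R_t)$, and each target of an $x$-edge from such a vertex, is visited during the block with probability at least $p^L$. Since $(R_t,x)\in\mathcal A_i\setminus\mathcal A_{i+1}$ and $H$ is not a regime, one of these vertices lies outside $H$.

A risky block thus changes component with probability at least $p^L$. A path in $G(\mathcal A_i)$ changes component at most $d2^d$ times. So the expected number of risky blocks is at most $d2^dp^{-L}$, and each costs at most $L$. ∎

Without feedback, the second level of the recurrence costs no logarithm.

**Lemma 17.** *Without feedback, $F_1(n)$ and $F_2(n)$ are bounded.*

*Proof.* Here $h=1$. Taking $r=L=1$ in (2) bounds $f_{1,0}$, and (1) then bounds $F_1$.

Consider an execution of width $2$ that stays in $\mathcal A_0$. Its plan is a fixed word. Call a step *branching* if it starts at a vertex $(s,R)$ outside the regimes and its input $x$ satisfies $|\{s\}\cdot x|\ge2$.

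Unless this is the last step, the next support $R\cdot x$ has size at most $2$ and has an allowed input. It therefore equals $\{s\}\cdot x$, and by Lemma 5 it occurs in a regime. So the step enters a regime with probability at least $p$. The expected number of branching steps is thus at most $1/p+1$.

Before a regime is entered, each stretch without branching steps has a deterministic sequence of states. Tracking its first state alone makes it an execution of width $1$. Hence
$$f_{2,0}(n)\le1+(1/p+2)\bigl(F_1(n)+1\bigr),$$
and (1) bounds $F_2$. ∎

### A.3 Proof of Proposition 8

Say that a function has *level $k$* if it is $O(n/\log^{(k)}n)$. Level $k$ implies level $k+1$, and level $0$ means bounded. By (1), $F_r$ has level $k$ whenever $f_{r,0}$ does.

Suppose that $F_{r-1}$ and $f_{r,i+1}$ have level $k$. For large $n$, take
$$L=\left\lfloor\frac{\log n}{2\log(1/p)}\right\rfloor$$
in (2). Then $p^{-L}\le\sqrt n$, so
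$$f_{r,i}(n)=O\!\left(\sqrt n\log n+\frac n{\log^{(k)}L}\right).$$
Thus $f_{r,i}$ has level $k+1$.

Taking $L=1$ in (2) shows that $f_{1,h-1}$ has level $0$. Now go through the $dh$ functions $f_{r,i}$ by increasing $r$ and, for each $r$, by decreasing $i$. Each step adds at most one level, so $F_d$ has level $dh-1$.

Without feedback, $h=1$ and $F_2$ has level $0$ by Lemma 17. So $F_d$ has level $d-2$.

Every strategy, run for $n$ steps from $s_0$, has expected cost at most $F_d(n)$. If $F_d$ has level $k$, Lemma 15 gives $C_n=O(g_k(n))$. ∎

## Appendix B. Proof of the lower bound

We prove Proposition 9. Since $C_n\le n\log|Y|$, only a linear lower bound is needed.

Let $K$ be a regime that is not mute. Then, for some support $R^*$ and some $m$, two strategies $\sigma,\sigma'$ admissible from $R^*$ give different laws of the first $m$ outputs from $\pi_{R^*}$.

Let $U=(U_R)_R$ be a tuple of independent random strategies of horizon $m$, indexed by the supports of $K$, where $U_R$ realizes uniform play from $R$. In a *round*, a sender holding the support $R$ plays $U_R$ for $m$ steps and tracks $R$. Consider $q$ rounds using independent copies $U^1,\dots,U^q$, started at an independent vertex $V$ of law $\pi$.

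By stationarity, the vertex at the start of round $j$ has law $\pi$. It is also independent of $U^j$. So the mutual information $\iota$ between $U^j$ and the outputs of round $j$ does not depend on $j$.

Given $U^j=u$, the law of these outputs is a mixture, with fixed positive weights, of the laws produced by $u_R$ from $\pi_R$. This mixture changes when $u_{R^*}$ is switched from $\sigma$ to $\sigma'$. Hence $\iota>0$.

Write $\mathbf U=(U^1,\dots,U^q)$, and let $\mathbf Y'$ be the outputs of all rounds. By independence and (I1),
$$I(\mathbf U;\mathbf Y'\mid V)\ge I(\mathbf U;\mathbf Y')\ge q\iota.$$
So some vertex $(s,R)$ satisfies $I(\mathbf U;\mathbf Y'\mid V=(s,R))\ge q\iota$.

Now start from $s_0$. Play a fixed word of length less than $d$ that reaches $s$ with probability at least $p^d$, and let $T$ be the state reached. Then play $q=\lfloor(n-d)/m\rfloor$ rounds starting with the support $R$, using a fixed input wherever the instructions are undefined. Since $T$ is independent of $\mathbf U$,
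$$C_n\ge I(\mathbf U;\mathbf Y)\ge I(\mathbf U;\mathbf Y\mid T)-\log d\ge p^dq\iota-\log d.\qquad∎$$

## Appendix C. Proofs on complexity

### C.1 Testing muteness

Fix a regime $K$. We define three families of matrices indexed by $K$.

- $M_{x,y,z}$ has entry $W(y,z,s'\mid x,s)$ from $(s,R)$ to $(s',R\cdot(x,z))$ if $x$ is allowed at $R$. Its other entries are zero.
- $\overline M_y$ is $\sum_{x,z}M_{x,y,z}$, with each row divided by the number of inputs allowed there. It describes one step of uniform play with output $y$.
- $\Delta_{x,y}$ equals $\sum_zM_{x,y,z}-\overline M_y$ in the rows where $x$ is allowed, and is zero in the other rows.

**Lemma 18.** *The regime $K$ is mute if and only if all the numbers*
$$\pi_R\,M_{x_1,y_1,z_1}\cdots M_{x_t,y_t,z_t}\,\Delta_{x,y}\,\overline M_{v_1}\cdots\overline M_{v_l}\,\mathbf 1\tag{3}$$
*vanish, for all supports $R$ of $K$, all $t,l\ge0$ and all choices of letters.*

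*Proof.* Write $u=y_1\dots y_t\,y\,v_1\dots v_l$. The number (3) is zero unless $x_1,\dots,x_t,x$ are all allowed when $R$ is tracked along $z_1\dots z_t$.

When they are, modify uniform play so that it plays $x$ after the history $(x_1,z_1)\dots(x_t,z_t)$. This changes the probability of the output $u$ by a positive multiple of (3). Both plays are mixtures of admissible strategies, so muteness forces (3) to vanish.

Conversely, let $\sigma$ be admissible from $R$, and let $\sigma_t$ follow $\sigma$ for $t$ steps and then play uniformly. The probabilities of $u$ under $\sigma_{t+1}$ and $\sigma_t$ differ by the sum of (3) over all $z_1\dots z_t$, with the inputs chosen by $\sigma$. If all these numbers vanish, then $\sigma$ has the same output law as uniform play. ∎

*Proof of Proposition 7.* For fixed $K$ and $R$, the numbers (3) are the values of a weighted automaton made of two copies of $K$. It uses the matrices $M$ in the first copy, $\Delta$ to pass to the second, and $\overline M$ in the second.

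Write its value on a word $w$ as $\alpha A_w\eta$. An automaton with $2|K|$ states vanishes on all words as soon as it vanishes on those of length less than $2|K|$. The sum of the squares of the latter values is
$$(\alpha\otimes\alpha)\sum_{j<2|K|}\Bigl(\sum_aA_a\otimes A_a\Bigr)^j(\eta\otimes\eta),$$
so it suffices to test this number for zero.

There are exponentially many arenas $\mathcal A_i$, each of exponential size. Their regimes, stationary laws and zero tests are computable in time polynomial in that size. This gives EXPTIME.

Without feedback, only $\mathcal A_0$ is needed. The support graph can be generated in polynomial space. What remains is a fixed number of stages of graph reachability, solving rational linear systems, and matrix arithmetic including powering. These problems are in NC, and hence take space polylogarithmic in their input size [6]. Composing the stages by recomputing intermediate bits on demand gives PSPACE. ∎

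### C.2 Hardness

**Without feedback.** It is PSPACE-complete to decide whether complete deterministic automata $A_1,\dots,A_m$ over an alphabet $\Gamma$ accept a common word [12].

Take their states, together with an initial state $s_0$ and a sink $\bot$. The inputs are $\Gamma\cup\{\#_0,\#_1\}$.

- A letter of $\Gamma$ acts as in the automata, fixes $s_0$ and $\bot$, and outputs $0$.
- From $s_0$ or an accepting state, $\#_b$ outputs $b$ and moves to the initial state of a uniformly chosen automaton.
- From any other state, $\#_b$ outputs $0$ and moves to $\bot$.

If all automata accept $w$, the input $\#_{b_1}w\#_{b_2}w\cdots$ transmits one bit every $|w|+1$ steps. If there is no common word, each $\#$ after the first leads to $\bot$ with conditional probability at least $1/m$. The expected number of outputs $1$ is then at most $m$, and (I3) gives $C_n=O(\log n)$.

**With perfect feedback.** It is EXPTIME-complete to decide whether the controller of a partially observable Markov decision process can avoid a given bad state with probability one [3, 7].

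Let an input be a pair $(a,b)$ of an action and a bit. Outside the bad state, the channel does one of the following, each with probability $1/2$:

- it returns to the initial state and outputs $(\mathsf{restart},b)$;
- it performs $a$ and outputs $(o,b)$, where $o$ is the resulting observation.

The bad state is absorbing and outputs a blank.

If a safe controller exists, the sender follows it, starts it afresh at each restart, and transmits one bit per step. Otherwise, by König's lemma, there is an $m$ such that every deterministic controller reaches the bad state within $m$ steps with positive probability. After any history, the channel then restarts and reaches the bad state within $m+1$ steps with probability at least $p^{m+1}$. The expected number of non-blank outputs is bounded, and (I3) gives $C_n=O(\log n)$. ∎

## Appendix D. Proof of Proposition 14

The *value* $v$ of a probabilistic automaton is the supremum of the acceptance probabilities of all words. It is undecidable whether $v=1$ [10]. As in [8], we place such an automaton inside a channel. The inputs are its letters, which drive it, together with $\#_0$ and $\#_1$.

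**Boundedness.** In an accepting state, $\#_b$ outputs $b$ and restarts the automaton. We call this a *success*. In any other state, $\#_b$ leads to a sink. Every step other than a success outputs a fair coin.

If $v=1$, any fixed number of bits can be sent with arbitrarily small error, so $C_n$ is unbounded.

If $v<1$, the expected number of successes is at most $v/(1-v)$. Given the inputs and the states, the divergence of the output law from the uniform law equals the number of successes. By convexity of divergence and (I2), $C_n\le v/(1-v)$.

**Vanishing error.** Now let all outputs be $0$ up to and including the first $\#$. From an accepting state, that input leads to an absorbing state in which $\#_b$ outputs $b$ and other inputs output $0$. From any other state, it leads to a sink that always outputs $0$.

If $v=1$, use the first half of the block for a word whose acceptance probability tends to $1$, and then send bits. This gives a positive rate with vanishing error.

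If $v<1$, every input yields the all-zero output with probability at least $1-v$. So every code with at least two messages has average error at least $(1-v)/2$. ∎
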